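\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dif}{\mathrm{d}}

\title{Mass Generation for Confined Membranes:\\ Bounding the Correlation Length
\thanks{\emph{Mathematics Subject Classification:} 60K35, 82B41, 41A15, 46E35}
\thanks{\emph{Key words:} membrane model, hard wall, entropic repulsion, correlation length, spectral gap, zeros lemma}}
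\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension $d\le3$ the membrane (or bi-Laplacian) model has exponentially decaying correlations in every convex confining potential, however weak. The potential need not be finite, symmetric or strictly convex. The correlation length $\ell$ is read off from its sublevel sets, the heights fluctuate on the scale $\ell^{2-d/2}$, and the spectral gap has order $\ell^{-4}$, with constants that depend only on $d$. For $d=2$ this confirms two predictions from the physics of fluid membranes. Between hard walls a distance $D$ apart, the correlation length has order $D$. Above a single wall, under a pressure $P$, both the mean height and the correlation length have order $P^{-1/3}$.

The proof adapts the argument by which Matveev, and then Hangelbroek, Narcowich and Ward, obtained exponential decay of Lagrange functions. After a local smoothing, the contacts between membrane and wall act like scattered interpolation sites, and a ``zeros lemma'' becomes available.
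\end{abstract}

\section{Introduction}
A fluid membrane without tension resists bending but not tilting. Its standard lattice description, the \emph{membrane model}, is a random height function $\phi:\Z^d\to\R$ with energy $\frac12\sum_x(\Delta\phi_x)^2$. In dimension $d\le3$ the free membrane is rough: across a distance $r$ its height fluctuates by about $r^\zeta$, where
\[
\zeta:=2-d/2 .
\]

Real membranes are usually confined, by a substrate or by their neighbors. Helfrich \cite{Hel} and Helfrich and Servuss \cite{HSe} argued that a two-dimensional membrane between walls a distance $D$ apart behaves like a collection of independent patches with diameter proportional to $D$. The same picture led Lipowsky and Leibler \cite{LL1,LL2} to predict that a membrane pressed against one wall by a small pressure $P$ has mean height and correlation length of order $P^{-1/3}$. In these calculations the walls are replaced by a smooth effective potential, whose curvature supplies a \emph{mass}, that is, an exponential rate of decay for correlations. The true potential has no curvature wherever it is finite, so the mass has to be generated by the fluctuations.

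For interfaces with gradient energy, such effects are well understood. Confinement between two walls is treated in \cite{BEF,Sak09}, and a wall with an external field in \cite{HV,Vel04}; see also the survey \cite{Vel06}. For $d\ge2$ the main tools are correlation inequalities and random walk representations, which come from the maximum principle.

The bi-Laplacian has no maximum principle, and much less is known about it. Sakagawa \cite{Sak12} estimated the free energy of the membrane between two walls. Buchholz, Deuschel, Kurt and Schweiger \cite{BDKS} estimated the probability of staying above one wall when $d=2,3$. Exponential decay was proved for a different mechanism, $\delta$-pinning, by Bolthausen, Cipriani and Kurt \cite{BCK} for $d\ge5$ and by Schweiger \cite{Sch} for $d\ge4$. There the field is a mixture of Gaussian fields, and the proofs depend on this. As far as we know, exponential decay has not been proved at any rate for a weakly confined membrane with one or two walls in dimension two or three.

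In this paper we prove it, at the predicted scale, for every convex potential $U:\R\to[0,\infty]$ that has minimum $0$ and tends to infinity. For weak potentials the scale $\ell$ is the solution of
\begin{equation}\label{balance}
\operatorname{length}\{t:U(t)\le\ell^{-d}\}=\ell^{\zeta}.
\end{equation}
Thus the free fluctuations of a patch of diameter $\ell$ cost one unit of potential energy. (Hryniv and Velenik \cite{HV} use an analogous balance for random walks.) Our main result, Theorem~\ref{main}, gives
\begin{equation}\label{twopoint}
|\Cov(\phi_x,\phi_y)|\le C\ell^{2\zeta}e^{-c|x-y|/\ell}
\end{equation}
in every finite volume, where $c$ and $C$ depend only on $d$. Both scales in \eqref{twopoint} are optimal, because away from the boundary the covariance is at least $c\ell^{2\zeta}$ for $|x-y|\le c\ell$.

The decay holds for nonlinear observables as well. We also obtain a Poincar\'e inequality whose constant $C\ell^4$ has optimal order, and the existence of the infinite volume limit.

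\subsection{Methodology}
The idea comes from kernel interpolation. Following Matveev \cite{Mat}, Hangelbroek, Narcowich and Ward \cite{HNW} show that a function which minimizes a Sobolev energy of order $m>d/2$, and which vanishes at all but one of a set of sites with mesh norm $h$, decays exponentially on the scale $h$. They compare the minimizer with a cut-off copy of itself. The lower order terms created by the cutoff are absorbed by a \emph{zeros lemma}, which does not depend on where the zeros lie. For the bending energy $m=2$, and $m>d/2$ is our condition $d\le3$. Related hole-filling arguments are used for pinned Gaussian membranes in \cite{BCK}, where the method is attributed to Maz'ya, and in \cite{Sch}.

By the Helffer--Sj\"ostrand formula \cite{HSj}, covariances are also given by a quadratic minimization problem. (Thoma \cite{Tho} applied this formula to unconfined membranes.) But the problem has no evident zeros. We create them by adding independent Gaussian multiples of disjoint bumps of width $\ell$ to the membrane. Auxiliary Gaussian variables are a familiar device (see, e.g., \cite{BB}); ours leave the long range covariances unchanged and keep the energy local. We show that, wherever the membrane has moderate height, the Hessian of the new energy controls a weighted average of its argument, with nonnegative weights. We know nothing else about these weights, which record where the membrane would meet the wall, and the zeros lemma needs nothing else.

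If $U$ grows only linearly, the membrane can make high excursions, in which there are no such zeros. We show that these excursions have small capacity. Here the comparison with a cut-off copy is used a second time. It is applied to the random membrane itself, which nearly minimizes the energy along any subspace of low dimension.

\subsection{Outline}
Section~\ref{S:model} defines the model and collects the standard facts we use. Section~\ref{S:sob} contains the deterministic estimates, including the zeros lemma. Section~\ref{S:height} bounds the heights from above and their variance from below. Section~\ref{S:cov} treats covariances and ends with the main theorem. Hard walls are discussed in Section~\ref{S:ex}.

\subsection{Notation}
Throughout, $d\in\{1,2,3\}$. The positive constants $c,C$ depend only on $d$, unless a subscript indicates otherwise. On $\Z^d$ we use the maximum norm $|x|$ and the cubes $B(z,r)=\{x\in\Z^d:|x-z|\le r\}$. We identify $\R^\Lambda$ with the functions on $\Z^d$ that vanish off $\Lambda$.

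For a lattice function $F$, $\|F\|_A$ is its $\ell_2(A)$ norm, $\|F\|=\|F\|_{\Z^d}$, and $\langle\cdot,\cdot\rangle$ is the inner product. The $\ell_1$ and $\ell_\infty$ norms are $\|F\|_1$ and $\|F\|_\infty$. Writing $y\sim x$ for nearest neighbors and $\nabla_k$ for forward differences, we set
\[
\Delta F_x=\sum_{y\sim x}(F_y-F_x),\qquad |\nabla F|_x=\sum_{y\sim x}|F_y-F_x|,\qquad
|\nabla^2F|_x^2=\sum_{j,k}(\nabla_j\nabla_kF_x)^2 .
\]
If $F$ has finite support, then $\|\nabla^2F\|=\|\Delta F\|$ by Plancherel's theorem. We call this the \emph{energy norm}. The product rule is
\begin{equation}\label{product}
\Delta(\omega F)_x=\omega_x\Delta F_x+\sum_{y\sim x}(\omega_y-\omega_x)(F_y-F_x)+F_x\Delta\omega_x .
\end{equation}

For a function $f$ on $\R^\Lambda$, the partial derivatives are $\partial_xf$, the gradient is $Df$, with Euclidean length $|Df|$, and $\partial_Ff=\langle Df,F\rangle$. We fix a smooth $\theta_0:\R^d\to[0,1]$ that equals $1$ on $[-1,1]^d$ and is supported in $[-\frac32,\frac32]^d$.

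\section{Confined Membranes}\label{S:model}

\subsection{The model}
A \emph{confining potential} is a lower semicontinuous convex function $U:\R\to[0,\infty]$ that has minimum $0$, is finite on an interval of positive length, and tends to $\infty$ at $\pm\infty$. For $\epsilon>0$, the set $\{U\le\epsilon\}$ is a compact interval of positive length. This length is concave in $\epsilon$, hence continuous.

\begin{definition}\label{model}
Let $\ell$ be the least $r\ge1$ for which $\{U\le r^{-d}\}$ has length at most $r^\zeta$, and let $s:=\ell^\zeta$. We measure heights from the midpoint of $\{U\le\ell^{-d}\}$, so that this interval is centered at $0$. For a finite set $\Lambda\subset\Z^d$, the confined membrane is the probability measure $\mu=\mu_\Lambda$ on $\R^\Lambda$ with density proportional to $e^{-W}$, where
\[
W(\phi)=\tfrac12\|\Delta\phi\|^2+\sum_{x\in\Lambda}U(\phi_x).
\]
\end{definition}

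Thus the membrane is clamped outside $\Lambda$ at the middle of the well. If $\ell>1$, then \eqref{balance} holds. We often use the identity $\ell^ds^2=\ell^4$.

\paragraph{Reduction to smooth potentials}
Outside $\{U\le\ell^{-d}\}$, convexity shows that $U$ grows with slope at least $\ell^{-d}/s$. Hence $U(\pm5s)\ge4\ell^{-d}$. Mollify $t\mapsto\min_r\{U(r)+\frac n2(t-r)^2\}$ with an even nonnegative kernel of width $1/n$. This gives smooth convex functions $U_n\ge0$, with bounded derivatives of all orders $\ge2$, that converge to $U$ pointwise. For large $n$ they satisfy, with the original $\ell$ and $s$,
\begin{equation}\label{H1}
U(\pm5s)\ge3\ell^{-d},\qquad U(0)\le2\ell^{-d},\qquad
U\le2\ell^{-d}\ \text{on }[-\tfrac s2,\tfrac s2]\ \text{ if }\ell>1 .
\end{equation}
By convexity, \eqref{H1} implies
\begin{equation}\label{H2}
\pm U'(\pm5s)\ge\frac{\ell^{-d}}{5s},\qquad U(t)\ge\ell^{-d}\Bigl(\frac{|t|}{5s}-1\Bigr).
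\end{equation}
Until Theorem~\ref{main}, $U$ denotes one of these smooth potentials. No constant will depend on the size of $U''$.

\subsection{Background on log-concave measures}
Let $\nu$ be a probability measure with density $e^{-\Phi}$ on a Euclidean space. Assume that $\Phi$ is smooth, with bounded Hessian $\Phi''\ge\lambda^{-1}\mathrm{Id}$.

\paragraph{Functional inequalities}
The Brascamp--Lieb and Bakry--\'Emery inequalities and Herbst's argument (see \cite[Chapters 4 and 5]{BGL}) give
\begin{equation}\label{BL}
\Var f\le\lambda\,\E|Df|^2,\qquad \Ent f^2\le2\lambda\,\E|Df|^2,
\end{equation}
and, for $1$-Lipschitz $f$ and $t>0$,
\begin{equation}\label{conc}
\nu(f-\E f>t)\le e^{-t^2/(2\lambda)}.
\end{equation}
We combine \eqref{BL} with the entropy inequality $\E[f^2k]\le\Ent f^2+\E f^2\log\E e^k$, taking $k=a\one_A$. This shows that
\begin{equation}\label{cap}
\nu(A)\le e^{-a}\quad\Longrightarrow\quad a\,\E[f^2\one_A]\le\E f^2+2\lambda\,\E|Df|^2 .
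\end{equation}

\paragraph{Near minimality}
For a fixed subspace $\cV$, we have the well-known bound
\begin{equation}\label{nearmin}
\E\Bigl[\Phi(\phi)-\min_{\phi+\cV}\Phi\Bigr]\le\dim\cV .
\end{equation}
Indeed, let $\phi^*$ be the minimizer on the coset. The bracket is at most $\langle D\Phi(\phi),\phi-\phi^*\rangle$, whose conditional mean on the coset is $\dim\cV$ by integration by parts.

\paragraph{The Helffer--Sj\"ostrand formula}
For vector fields $G=(G_x)$ and $G'$ with components in the Sobolev space $H^1(\nu)$, let
\begin{equation}\label{form}
\cQ(G,G')=\E\Bigl[\sum_x\langle DG_x,DG'_x\rangle+\Phi''(G,G')\Bigr],\qquad\cQ(G)=\cQ(G,G).
\end{equation}
Given $f\in H^1(\nu)$, there is a unique $G$ with $\cQ(G,G')=\E\langle Df,G'\rangle$ for all $G'$. It satisfies (see \cite{HSj,NS})
\begin{equation}\label{HS}
\Cov(f,g)=\E\langle G,Dg\rangle\quad\text{for all }g\in H^1(\nu),\qquad\Var f=\cQ(G).
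\end{equation}

\paragraph{One variable}
If $\tau$ is a real random variable with finite variance, Hoeffding's identity provides a positive measure $T$ on $\R$, with total mass $\Var\tau$, such that
\begin{equation}\label{Hoef}
\Cov(\tau,k(\tau))=\int k'\,\dif T
\end{equation}
for all smooth $k$ with $k'$ bounded. To see this, write the left side as $\frac12\E[(\tau-\tau')\int_{\tau'}^\tau k']$, where $\tau'$ is an independent copy of $\tau$. We also use the fact that a log-concave density on $\R$ with mean $0$ and variance $1$ lies between two absolute positive constants on $[-\frac19,\frac19]$ \cite[Theorem 5.14]{LV}.

\section{Sobolev bounds on subsets of $\Z^d$}\label{S:sob}

\subsection{Functions with scattered zeros}
We need a lattice version of the zeros lemma of \cite{HNW}, with averages in place of point values. For $z\in\Z^d$ and an integer $h\ge1$, put $B=B(z,20h)$ and
\[
N_{z,h}(F)=\max_B|F|+h^{1/2}\max_{x\ne y\in B}\frac{|F_x-F_y|}{|x-y|^{1/2}}+h^{\zeta-1}\|\nabla F\|_B .
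\]

\begin{lemma}[Zeros Lemma]\label{zeros}
For each $\sigma\in\{\pm1\}^d$, let $p_\sigma$ be a probability vector supported in $\{x\in B:\sigma_k(x_k-z_k)\ge h\text{ for all }k\}$. Then every $F:\Z^d\to\R$ satisfies
\[
N_{z,h}(F)\le C\Bigl(h^\zeta\|\nabla^2F\|_{B(z,22h)}+\sum_\sigma|\langle p_\sigma,F\rangle|\Bigr).
\]
\end{lemma}

\begin{proof}
Choose $\omega\in C_c^\infty((-1,1)^d)$ whose integer translates sum to $1$. For $y\in\R^d$, let
\[
\widetilde F(y)=\sum_x\omega(y-x)\Bigl(F_x+\sum_k(y_k-x_k)\nabla_kF_x\Bigr).
\]
This extension interpolates $F$ and reproduces affine functions. On $x+[0,1]^d$ it depends only on the values of $F$ in $X=x+\{0,1,2\}^d$.

In finite dimensions, a seminorm is bounded by a multiple of any seminorm whose kernel it annihilates. Hence the second derivatives of $\widetilde F$ have $L_2$ norm at most $C\|\nabla^2F\|_X$ on this unit cube. Likewise, the differences of $F$ along its edges are bounded by $C$ times the $L_2$ norm of the gradient of $\widetilde F$ there.

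Now apply Poincar\'e's inequality and the embedding $W_2^2\subset C^{1/2}$, which holds for $d\le3$, on $z+[-21h,21h]^d$. By scaling, there is an affine function $P$ with
\[
N_{z,h}(F-P)\le Ch^\zeta\|\nabla^2F\|_{B(z,22h)}.
\]
Write $P(x)=P(z)+a\cdot(x-z)$, and choose $\sigma$ with $\sigma_ka_k\ge0$ for all $k$. Then
\[
\langle p_\sigma,P\rangle\ge P(z)+h\sum_k|a_k|,\qquad\langle p_{-\sigma},P\rangle\le P(z)-h\sum_k|a_k| .
\]
Consequently $N_{z,h}(P)\le C(|P(z)|+h\sum_k|a_k|)\le C\max_\sigma|\langle p_\sigma,P\rangle|$. The lemma follows, because $|\langle p_\sigma,P\rangle|\le|\langle p_\sigma,F\rangle|+N_{z,h}(F-P)$.
\end{proof}

In particular, if $F$ has finite support and vanishes on a translate of $h\Z^d$, then for all $x$ and $y$
\begin{equation}\label{grid}
\|F\|_\infty\le Ch^\zeta\|\Delta F\|,\qquad|F_x-F_y|\le Ch^\zeta(|x-y|/h)^{1/2}\|\Delta F\| .
\end{equation}
This has the following consequence for random functions.

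\begin{corollary}\label{chain}
Let $\cD\subset B(z,2\rho)$, and give $\R^\cD$ the energy norm. Let $\eta$ be a centered random element of $\R^\cD$ that satisfies \eqref{conc} with $\lambda=1$. For an integer $1\le h\le6\rho$, let $P_h$ be the orthogonal projector onto the functions that vanish on a given translate of $h\Z^d$. Then
\[
\E\|P_h\eta\|_\infty\le Ch^\zeta\sqrt{\log(12\rho/h)} .
\]
\end{corollary}

\begin{proof}
By \eqref{grid} and \eqref{conc}, the increments of $P_h\eta$ are sub-Gaussian with parameter $Ch^\zeta(|x-y|/h)^{1/2}$. Dudley's entropy bound \cite[Theorem 8.1.3]{Ver} shows that the maximum of $|P_h\eta|$ over one cell of the grid has mean at most $Ch^\zeta$. By \eqref{grid}, this maximum is a $Ch^\zeta$-Lipschitz function of $\eta$. Apply \eqref{conc} and a union bound over the at most $C(\rho/h)^d$ cells that meet $\cD$.
\end{proof}

\subsection{Cutoffs}
The next lemma is a Caccioppoli inequality for the bending energy.

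\begin{lemma}\label{cutoff}
There is $c_1\in(0,1]$, depending only on $d$, with the following property. If $\rho\ge4$, $\theta_x=\theta_0((x-z)/\rho)$ and $F=\theta^4u$ for some $u:\Z^d\to\R$, then
\[
\langle\Delta u,\Delta F\rangle\ge c_1\|\Delta F\|^2-C\rho^{-4}\|u\|^2_{B(z,2\rho)} .
\]
\end{lemma}

\begin{proof}
Neither side depends on $u$ outside $B(z,2\rho)$, so we set $u=0$ there. Put
\[
X=\|\theta^2\Delta u\|,\qquad Y=\rho^{-2}\|u\|,\qquad e=\rho^{-1}\theta|\nabla u|+\rho^{-2}|u| .
\]
For $y\sim x$ we have $|\theta_y^4-\theta_x^4|\le C(\rho^{-1}\theta_x^3+\rho^{-4})$ and $|\Delta(\theta^4)_x|\le C(\rho^{-2}\theta_x^2+\rho^{-4})$. By \eqref{product},
\[
|\Delta F-\theta^4\Delta u|\le C\theta^2e+C\rho^{-4}(|u|+|\nabla u|).
\]
Difference operators are bounded on $\ell_2$, so
\begin{equation}\label{XY}
\langle\Delta u,\Delta F\rangle\ge X^2-CX\|e\|-CY^2,\qquad\|\Delta F\|\le X+C\|e\|+CY .
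\end{equation}
Summation by parts, with the sums taken over edges, gives
\[
\sum(\theta_xu_x-\theta_yu_y)^2=-\langle u,\theta^2\Delta u\rangle+\sum u_xu_y(\theta_x-\theta_y)^2\le\|u\|X+C\rho^{-2}\|u\|^2 .
\]
Since $\theta_x|u_y-u_x|\le|\theta_yu_y-\theta_xu_x|+C\rho^{-1}|u_y|$, it follows that $\|e\|^2\le C(XY+Y^2)$. By Young's inequality, \eqref{XY} now yields $\langle\Delta u,\Delta F\rangle\ge\frac12X^2-CY^2$ and $\|\Delta F\|^2\le C(X^2+Y^2)$.
\end{proof}

We also need a Gagliardo--Nirenberg inequality. If $F$ has finite support, splitting its Fourier integral at frequency $1/r$ gives $\|F\|_\infty\le C(r^{-d}\|F\|_1+r^\zeta\|\Delta F\|)$ for all $r>0$. The choice $r=\ell M^{1/(4+d)}$ shows that
\begin{equation}\label{GN}
\|\Delta F\|^2+\ell^{-d}s^{-1}\|F\|_1\le M\quad\Longrightarrow\quad\|F\|_\infty\le CM^{4/(4+d)}s .
\end{equation}

\section{The Height Function}\label{S:height}

\subsection{Large Heights Have Small Capacity}
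Fix $z\in\Z^d$ and $R\ge10$. Write $\rho=R\ell$, $B_R=B(z,R\ell)$ and $\cD=\Lambda\cap B_{2R}$. Let $\mu^\xi$ be the conditional law of $\phi$, given arbitrary values $\xi$ on $\Lambda\setminus\cD$. Let $b$ be the mean of $\phi$ under $\mu^\xi$, and put $\eta=\phi-b\in\R^\cD$. With respect to the energy norm, $\mu^\xi$ satisfies \eqref{BL} and \eqref{conc} with $\lambda=1$.

Some translate of $(\lceil4\rho\rceil+2)\Z^d$ misses $\cD$. So \eqref{grid} gives
\begin{equation}\label{box}
\|F\|_\infty\le C\rho^\zeta\|\Delta F\|,\qquad\|F\|\le C\rho^2\|\Delta F\|\qquad(F\in\R^\cD),
\end{equation}
and Corollary~\ref{chain} shows that $\|\eta\|_\infty$ has mean at most $CR^\zeta s$. Since $8-2\zeta=4+d$, \eqref{conc} implies that, for $\delta>0$ and $R\ge R_0(\delta)$,
\begin{equation}\label{fluct}
\mu^\xi\bigl(\|\eta\|_\infty>\tfrac18\delta R^4s\bigr)\le\exp(-c\delta^2R^{4+d}).
\end{equation}
The potential enters through the mean. We show that a bound for $b$ on $B_{2R}$ improves on $B_R$.

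\begin{lemma}\label{improve}
There are $\delta>0$ and $R_0$, depending only on $d$, with the following property. Suppose that $R\ge R_0$ and $\max_{B_{2R}}|b|\le17\delta R^4s$. Then, with $\mu^\xi$-probability at least $\frac12$, we have $\|\eta\|_\infty\le\frac18\delta R^4s$ and there is $F\in\R^\cD$ with
\[
\max_{B_R}|\phi-F|\le\frac s{16},\qquad\|F\|_\infty\le\tfrac14\delta R^4s,\qquad\|\Delta F\|^2\le R^{4+d}.
\]
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $\delta$, and $R_0$ is chosen after $\delta$.

Let $h=\lceil\ell/R\rceil$ and $\eta^\perp=P_h\eta$, for the grid $h\Z^d$. The complementary projector $\Pi=\mathrm{Id}-P_h$ is discrete thin plate spline interpolation on this grid, and its rank is at most $CR^{2d}$. If $h=1$, then $\eta^\perp=0$. Otherwise $\ell>1$ and $h\le2\ell/R$, and Corollary~\ref{chain} bounds the mean of $\|\eta^\perp\|_\infty$ by $CsR^{-\zeta}\sqrt{\log R}$. In both cases, \eqref{H1} shows that with probability at least $\frac78$,
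\begin{equation}\label{small}
\|\eta^\perp\|_\infty\le s/16\qquad\text{and}\qquad U(\eta^\perp_x)\le2\ell^{-d}\ \text{ for all }x .
\end{equation}

With $\theta$ as in Lemma~\ref{cutoff}, set
\[
u=\phi-\eta^\perp=b+\Pi\eta,\qquad F=\theta^4u .
\]
Then $F$ lies in the nonrandom subspace $\cV=\theta^4(\R b+\operatorname{range}\Pi)$ of $\R^\cD$, which has dimension $n\le CR^{2d}$. Let $\Gamma=W(\phi)-\min_{\phi+\cV}W$, and let $Z$ be the energy norm of the orthogonal projection of $\eta^\perp$ onto $\cV$. By \eqref{nearmin} and \eqref{BL}, $\Gamma$ and $Z^2$ each have mean at most $n$. So, with probability at least $\frac12$, we have \eqref{small}, $\Gamma+Z^2\le8n$ and $\|\eta\|_\infty\le\frac18\delta R^4s$ simultaneously. We work on this event, where $|u|\le18\delta R^4s$ on $B_{2R}$.

We compare $\phi$ with the cut-off configuration
\[
\phi-\epsilon F=(1-\epsilon\theta^4)\phi+\epsilon\theta^4\eta^\perp,\qquad\epsilon=c_1/2 .
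\]
At each site this is a convex combination. Therefore
\begin{align*}
-\Gamma&\le W(\phi-\epsilon F)-W(\phi)\\
&\le-\epsilon\langle\Delta u,\Delta F\rangle+\epsilon Z\|\Delta F\|+\tfrac12\epsilon^2\|\Delta F\|^2
-\epsilon\sum_{x\in\cD}\theta_x^4\bigl(U(\phi_x)-2\ell^{-d}\bigr).
\end{align*}
By \eqref{H2} and \eqref{small}, the last sum is at least $\ell^{-d}\|F\|_1/(5s)-CR^d$. Using Lemma~\ref{cutoff} and $\epsilon Z\|\Delta F\|\le\frac12Z^2+\frac12\epsilon^2\|\Delta F\|^2$, we obtain
\[
\|\Delta F\|^2+\ell^{-d}s^{-1}\|F\|_1\le C\bigl(\rho^{-4}\|u\|_{B_{2R}}^2+R^{2d}\bigr)\le C\bigl(\delta^2R^{4+d}+R^{2d}\bigr).
\]
As $d<4$, this is at most $C\delta^2R^{4+d}$ for $R\ge R_0(\delta)$. Then \eqref{GN} gives $\|F\|_\infty\le C\delta^{8/(4+d)}R^4s$. The exponent $8/(4+d)$ exceeds $1$, so a small $\delta$ gives both bounds on $F$. Finally, $\phi-F=\eta^\perp$ on $B_R$.
\end{proof}

From now on $\delta$ is fixed, and $R_0$ is so large that \eqref{fluct} holds and $\delta R_0^4\ge1$.

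\begin{proposition}\label{height}
For $z\in\Z^d$ and $K\ge1$, the event $A=\{\max_{B(z,2\ell)}|\phi|>Ks\}$ satisfies
\[
\mu(A)\le C\exp(-cK^{1+d/4}),\qquad
\E[f^2\one_A]\le CK^{-d/4}\bigl(\E f^2+\ell^4\E|Df|^2\bigr)
\]
for every $f\in H^1(\mu)$.
\end{proposition}

\begin{proof}
For $R\ge R_0$, let $A_R=\{\max_{B_R}|\phi|>\delta R^4s\}$. We claim that, for every $\xi$,
\begin{equation}\label{onescale}
\mu^\xi(A_R\setminus A_{2R})\le\exp(-cR^{4+d}).
\end{equation}
If $\max_{B_{2R}}|b|>17\delta R^4s$, then $\|\eta\|_\infty>\delta R^4s$ outside $A_{2R}$. Otherwise Lemma~\ref{improve} applies, and any one configuration in its event shows that
\[
\max_{B_R}|b|\le\bigl(\tfrac18+\tfrac14\bigr)\delta R^4s+\tfrac1{16}s\le\tfrac12\delta R^4s .
\]
Then $\|\eta\|_\infty>\frac12\delta R^4s$ on $A_R$. In both cases \eqref{fluct} gives \eqref{onescale}.

By \eqref{box}, we may apply \eqref{cap} to $\mu^\xi$ in the $\ell_2$ metric, with $\lambda=CR^4\ell^4$. Integrating over $\xi$, we get
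\[
\E[f^2\one_{A_R\setminus A_{2R}}]\le CR^{-d}\bigl(\E f^2+\ell^4\E|Df|^2\bigr).
\]
Each configuration is bounded, so $A_R\subset\bigcup_{k\ge0}(A_{2^kR}\setminus A_{2^{k+1}R})$. Summing over $k$ gives
\begin{equation}\label{AR}
\mu(A_R)\le C\exp(-cR^{4+d}),\qquad\E[f^2\one_{A_R}]\le CR^{-d}\bigl(\E f^2+\ell^4\E|Df|^2\bigr).
\end{equation}
If $K\ge\delta R_0^4$, take $\delta R^4=K$. For smaller $K$, it suffices to enlarge $C$.
\end{proof}

\subsection{A Lower Bound for the Variance}

\begin{proposition}\label{lower}
If $\ell>1$ and $B(x,\ell)\subset\Lambda$, then $\Var\phi_x\ge cs^2$.
\end{proposition}

\begin{proof}
Take $z=x$. If the hypothesis on $b$ in Lemma~\ref{improve} fails, then either $A_{2R}$ occurs or $\|\eta\|_\infty>\delta R^4s$. By \eqref{AR} and \eqref{fluct}, we can fix $R=R(d)\ge R_0$ so that this has probability at most $\frac12$. Thus, with probability at least $\frac14$, there is an $F$ with $|\phi-F|\le s/16$ on $B_R$, $\|F\|_\infty\le Cs$ and $\|\Delta F\|\le C$.

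Lemma~\ref{zeros}, with $h=\lceil\ell\rceil$, gives $|F_y-F_x|\le Cs(|y-x|/\ell)^{1/2}$ on $B(x,\ell)$. So there is $\epsilon=\epsilon(d)\in(0,1)$ such that, on this event,
\[
|\phi_y-\phi_x|\le s/4\ \text{ for }y\in B(x,\epsilon\ell),\qquad|\phi|\le Cs\ \text{ on }B_R .
\]

Let $w_y=\theta_0(2(y-x)/(\epsilon\ell))$. This function is supported in $B(x,\epsilon\ell)$ and satisfies $w_x=1$, $\|\Delta w\|\le C/s$ and $\|\Delta^2w\|_1\le C/s^2$. Suppose that the event occurs, that $\phi_x\le0$, and that $0\le t\le s/4$. On the support of $w$ we have $\phi_y\le\phi_y+tw_y\le s/2$. By convexity and \eqref{H1}, $U(\phi_y+tw_y)\le U(\phi_y)+2\ell^{-d}$ there. Hence
\[
W(\phi+tw)-W(\phi)\le t\langle\phi,\Delta^2w\rangle+\tfrac12t^2\|\Delta w\|^2+C\le C .
\]
If $\phi_x>0$, the same holds for $-s/4\le t\le0$. Therefore
\[
\varrho(\phi):=\Bigl(\int e^{W(\phi)-W(\phi+tw)}\dif t\Bigr)^{-1}\le C_0/s
\]
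with probability at least $\frac14$, for some $C_0=C_0(d)$.

Now $\varrho(\phi)$ is the conditional density of $\phi_x$ given $\phi-\phi_xw$. For any interval $I$ of length $s/(8C_0)$, it follows that $\mu(\phi_x\in I,\ \varrho\le C_0/s)\le\frac18$, and so $\mu(\phi_x\notin I)\ge\frac18$. Centering $I$ at $\E\phi_x$ finishes the proof.
\end{proof}

\section{The Covariance}\label{S:cov}

\subsection{Contacts as Scattered Zeros}
Let $L=\lceil\ell\rceil$. For $i\in\Z^d$, put
\[
z_i=10Li,\quad Q_i=B(z_i,L),\quad Q_i^*=B(z_i,3L),\quad v_i(x)=\theta_0((x-z_i)/L).
\]
Both $v_i$ and $\Delta v_i$ are supported in $Q_i^*$, and $\|\Delta v_i\|\le C/s$. Let $I=\{i:Q_i^*\subset\Lambda\}$. Take independent centered Gaussian variables $(\tau_i)_{i\in I}$ with variance $s^2$, independent of $\phi$, and define
\[
\psi=\phi+\sum_{i\in I}\tau_iv_i .
\]

For $i\in I$, let $W_i(\phi)=\sum_{x\in Q_i^*}\bigl(\frac12(\Delta\phi_x)^2+U(\phi_x)\bigr)$, and let $W_\circ=W-\sum_{i\in I}W_i$. Adding a multiple of $v_i$ to $\phi$ changes only $W_i$. Hence $\psi$ has density proportional to $e^{-\widetilde W}$, where $\widetilde W=W_\circ+\sum_{i\in I}\widetilde W_i$ and
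\[
\widetilde W_i(\psi)=-\log\int e^{-J_i(\psi,t)}\dif t,\qquad J_i(\psi,t)=W_i(\psi-tv_i)+\frac{t^2}{2s^2}.
\]
Given $\psi$, the $\tau_i$ are independent, with densities $\varrho_i=e^{\widetilde W_i-J_i}$. Each of these satisfies \eqref{BL} with $\lambda=s^2$. We write $\E_\psi$ for the conditional expectation and put $m_i=\E_\psi\tau_i$.

The Hessians of $\widetilde W$ and $\widetilde W_i$ at $\psi$ are denoted by $H$ and $H_i$, with $H_i=0$ for $i\notin I$. Note that $H_i$ involves only the coordinates in $B(z_i,4L)$. We compute it by a local form of Pr\'ekopa's theorem, of the kind used by Ball, Barthe and Naor \cite{BBN}.

\begin{lemma}\label{hessian}
For $i\in I$ and $\psi,F\in\R^\Lambda$, there is a bounded function $\gamma=\gamma_i^F(t)$, depending linearly on the restriction of $F$ to $B(z_i,4L)$, such that $\partial_F\varrho_i=-(\gamma\varrho_i)'$ and
\[
\|\Delta F\|_{Q_i^*}^2+s^{-2}\E_\psi\gamma(\tau_i)^2\le CH_i(F,F).
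\]
\end{lemma}

\begin{proof}
We drop the index $i$ and write derivatives of $J$ as subscripts. Let $k=J_F-\E_\psi J_F$, so that $\partial_F\varrho=-k\varrho$. Define $\gamma(t)=\varrho(t)^{-1}\int_{-\infty}^tk\varrho$. Then $\gamma'-J_t\gamma=k$. Since $k$ is Lipschitz with mean zero and $J_{tt}$ lies between positive constants, $\gamma$ is bounded and its derivatives grow at most polynomially.

We integrate by parts twice, using $J_{Ft}=k'=\gamma''-J_t\gamma'-J_{tt}\gamma$, to get
\[
\E_\psi k^2=-\E_\psi[\gamma J_{Ft}]=\E_\psi[\gamma'^2+J_{tt}\gamma^2].
\]
Consequently,
\begin{align*}
H_i(F,F)&=\E_\psi J_{FF}-\E_\psi k^2=\E_\psi\bigl[J_{FF}+2\gamma J_{Ft}+\gamma^2J_{tt}+\gamma'^2\bigr]\\
&\ge\E_\psi\bigl[\|\Delta F-\gamma\Delta v\|_{Q^*}^2+s^{-2}\gamma^2\bigr].
\end{align*}
The result follows because $\|\Delta v\|\le C/s$.
\end{proof}

Adding the Hessian of $W_\circ$, we obtain
\begin{equation}\label{coercive}
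\|\nabla^2F\|^2+\sum_iH_i(F,F)\le CH(F,F).
\end{equation}
In particular $\widetilde W$ is uniformly convex on $\R^\Lambda$. Its Hessian is bounded, because $H_i(F,F)\le\E_\psi J_{FF}$. The next lemma produces the zeros.

\begin{lemma}\label{contact}
Let $i\in I$ and $K\ge1$. Suppose that $\max_{Q_i}|\psi|\le Ks$ and $|m_i|\le Ks$. Then there is a probability vector $p_i=p_i(\psi)$, supported in $Q_i^*$, such that
\[
\langle p_i,F\rangle^2\le C_Ks^2H_i(F,F)\qquad\text{for all }F\in\R^\Lambda .
\]
\end{lemma}

\begin{proof}
We again drop the index $i$, and we compute $\partial_Fm$ in two ways. By Lemma~\ref{hessian} it equals $\E_\psi\gamma$. It also equals the conditional covariance of $\tau$ and $-J_F$. With $T$ as in \eqref{Hoef}, this gives
\[
\E_\psi\gamma=\Var_\psi(\tau)\,\langle\Delta F,\Delta v\rangle+\langle q,F\rangle,\qquad
q_x:=v_x\int U''(\psi_x-tv_x)\,T(\dif t)\ge0 .
\]
Since $\Var_\psi\tau\le s^2$, Lemma~\ref{hessian} shows that $\langle q,F\rangle^2\le Cs^2H_i(F,F)$. We will take $p_i=q/\|q\|_1$. As $\|q\|_1\ge\langle q,v\rangle=:\beta$, it remains to show that $\beta\ge c_K$.

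Let $X=(\tau-m)/s$, and set
\[
a(t)=\sum_{x\in Q^*}U\bigl(\psi_x-(m+st)v_x\bigr),\qquad a_1(t)=a(t)-a(0)-a'(0)t\ge0 .
\]
The conditional density of $X$ is $e^{-a_0-a_1}$, where $a_0$ is a quadratic polynomial with $a_0''=\kappa:=1+s^2\|\Delta v\|^2\le C$. By \eqref{Hoef} and integration by parts,
\[
\beta=\E_\psi[Xa_1'(X)]=1-\kappa\Var_\psi X .
\]
We may assume that $\beta\le\frac12$, so that $c\le\Var_\psi X\le1$. The density of $X$ then lies between two positive constants on some interval $[-c',c']$, with $c'=c'(d)$. Thus the convex function $a_0+a_1$ is bounded there. It follows that $|a_0(0)|+|a_0'(0)|\le C$, and that $a_1(t)\le C|t|$ for $|t|\le c'$.

Put $t_0=2K+5$. Every summand of $a$ is convex, and $v=1$ on $Q$. So the hypotheses and \eqref{H2} give
\[
a_1'(t_0)-a_1'(-t_0)\ge s\,\#Q\,\bigl(U'(5s)-U'(-5s)\bigr)\ge\tfrac25 .
\]
Reflecting if necessary, assume that $a_1'(t_0)\ge\frac15$. Then $a_1(t_1)=1$ for some $t_1\in[c,t_0+5]$. On $[0,t_1]$ the density is at least $c_K$, and $a_1(t_1/2)\le\frac12$ by convexity. Since $ta_1'(t)\ge0$ everywhere,
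\[
\beta\ge c_K\int_{t_1/2}^{t_1}ta_1'(t)\,\dif t\ge c_K\,t_1/4 .\qedhere
\]
\end{proof}

\subsection{Rapid Decay of the Helffer--Sj\"ostrand Solution}
From now on $\cQ$ is the form \eqref{form} for the law of $\psi$, and $G=G(\psi)\in\R^\Lambda$ is a vector field in its domain. Lemma~\ref{contact} supplies zeros only where the heights are moderate. Because the remaining configurations have small capacity, the first term of $\cQ$ makes up for the missing zeros.

\begin{proposition}\label{averaged}
Every such $G$ satisfies $\sum_{i\in\Z^d}\E\,N_{z_i,L}(G)^2\le Cs^2\cQ(G)$.
\end{proposition}

\begin{proof}
For $j\in I$, let $\cG_j$ be the event that the hypotheses of Lemma~\ref{contact} hold at $j$. For $j\notin I$, let $\cG_j$ be the certain event, and let $p_j$ be the point mass at a site of $Q_j^*\setminus\Lambda$, where $G$ vanishes.

Let $f=f(\psi)$ be smooth with compact support, and write $\|f\|_*^2=\E f^2+\ell^4\E|Df|^2$. For $j\in I$, Gaussian integration by parts gives $\E[f^2\tau_j^2]=s^2\E f^2+2s^2\E[f\tau_j\partial_{v_j}f]$. By the inequalities of Jensen and Young, and because $s^2\|v_j\|^2\le C\ell^4$,
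\[
\E[f^2m_j^2]\le\E[f^2\tau_j^2]\le Cs^2\|f\|_*^2 .
\]
Outside $\cG_j$, one of $|m_j|$, $|\tau_j|$ and $\max_{Q_j}|\phi|$ exceeds $Ks/2$. We handle the first two by Chebyshev's inequality, and the third by Proposition~\ref{height}, applied for fixed $\tau$. For $K\ge2$ this gives $\E[f^2(1-\one_{\cG_j})]\le CK^{-d/4}\|f\|_*^2$.

Fix $K=K(d)$ so that this last constant is at most $2^{-d-1}$, and let $\cG^i=\bigcap_{\sigma\in\{\pm1\}^d}\cG_{i+\sigma}$. Then
\begin{equation}\label{hardy}
\E f^2\le2\,\E[f^2\one_{\cG^i}]+\ell^4\E|Df|^2 .
\end{equation}
By density, this holds for all $f\in H^1$.

We apply \eqref{hardy} to the average $f_i$ of $G$ over $Q_i$. On $\cG^i$, Lemmas~\ref{zeros} and \ref{contact}, with the vectors $p_{i+\sigma}$, show that
\[
f_i^2\le Cs^2\Bigl(\|\nabla^2G\|^2_{B(z_i,22L)}+\sum_\sigma H_{i+\sigma}(G,G)\Bigr).
\]
Moreover, $\ell^4|Df_i|^2\le s^2\sum_{x\in Q_i}|DG_x|^2$. The cubes have bounded overlap, so \eqref{coercive} gives $\sum_i\E f_i^2\le Cs^2\cQ(G)$.

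Finally we use Lemma~\ref{zeros} once more, now with the uniform probability vectors on the cubes $Q_{i+\sigma}$. It bounds $N_{z_i,L}(G)^2$ by $C\bigl(s^2\|\nabla^2G\|^2_{B(z_i,22L)}+\sum_\sigma f_{i+\sigma}^2\bigr)$ for every $\psi$. Take expectations and sum over $i$.
\end{proof}

The errors caused by a cutoff can now be absorbed. In place of iterating over annuli as in \cite{HNW}, we use a single exponential weight, in the manner of Combes and Thomas \cite{CT}. We have no useful upper bound for $H_i$, so the weight must be constant on the coordinates that $H_i$ involves.

\begin{lemma}\label{weight}
For each $x\in\Z^d$ there is a function $S:\Z^d\to(0,\infty)$, constant on every cube $B(z_i,4L)$, such that $S_x\le C$, $S_y\ge c\,e^{c|x-y|/\ell}$ for all $y$, and
\[
\cQ(SG,S^{-1}G)\ge\tfrac12\cQ(G)\qquad\text{for all }G .
\]
\end{lemma}

\begin{proof}
Choose a smooth $\chi\ge0$ that equals $1$ on $[-4,4]^d$ and is supported in $[-6,6]^d$, with $\sum_j\chi(\cdot-10j)=1$. For $0<\alpha\le1$, let
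\[
S=e^{\alpha\vartheta},\qquad\vartheta(y)=\sum_j\frac{|z_j-x|}L\,\chi\Bigl(\frac{y-z_j}L\Bigr).
\]
Then $\vartheta$ is constant on each $B(z_i,4L)$ and differs from $|y-x|/L$ by at most $6$. Its derivatives of order $k=1,2$ are bounded by $CL^{-k}$.

Replacing $(G,G)$ by $(SG,S^{-1}G)$ does not change the terms of $\cQ$ that contain $DG$, the forms $H_i$, or the diagonal terms containing $U''$. Each remaining term $(\Delta G_y)^2$ becomes $(\Delta G_y+r_y^+)(\Delta G_y+r_y^-)$, where $r^\pm=S^{\mp1}\Delta(S^{\pm1}G)-\Delta G$. By \eqref{product},
\[
|r^\pm|\le C\alpha\bigl(L^{-1}|\nabla G|+L^{-2}|G|\bigr).
\]
Proposition~\ref{averaged} therefore gives
\[
\E\|r^\pm\|^2\le C\alpha^2s^{-2}\sum_i\E\,N_{z_i,L}(G)^2\le C\alpha^2\cQ(G).
\]
Together with \eqref{coercive}, this shows that $|\cQ(SG,S^{-1}G)-\cQ(G)|\le C\alpha\cQ(G)$. Take $\alpha=\alpha(d)$ small.
\end{proof}

\subsection{The Membrane is Massive}
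We return to an arbitrary confining potential and prove the main result.

\begin{theorem}[Correlation Length]\label{main}
Let $d\in\{1,2,3\}$. There are $c,C>0$, depending only on $d$, with the following property. Let $U$ be a confining potential, let $\Lambda\subset\Z^d$ be finite, and let $\ell$ and $\mu=\mu_\Lambda$ be as in Definition~\ref{model}. Then, for all $f,g\in C^1(\R^\Lambda)$ with bounded gradients,
\begin{align}
|\Cov(f,g)|&\le C\ell^{2\zeta}\sum_{x,y\in\Lambda}e^{-c|x-y|/\ell}\,\|\partial_xf\|_{L_2(\mu)}\|\partial_yg\|_{L_2(\mu)},\label{decay}\\
\Var f&\le C\ell^4\,\E|Df|^2.\label{gap}
\end{align}
For all $x$ and all $t\ge0$,
\begin{equation}\label{tail}
\mu(|\phi_x|>t\ell^\zeta)\le C\exp(-ct^{1+d/4}).
\end{equation}
If $\ell>1$ and $B(x,\ell)\subset\Lambda$, then
\begin{equation}\label{sharp}
\Cov(\phi_x,\phi_y)\ge c\ell^{2\zeta}\qquad\text{for }|x-y|\le c\ell .
\end{equation}
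\end{theorem}

\begin{proof}
The unnormalized densities for the potentials $U_n$ of Section~\ref{S:model} converge pointwise and are dominated by a Gaussian. So it suffices to treat smooth $U$. The bound \eqref{tail} is then contained in Proposition~\ref{height}.

Let $\bar f(\psi)=\E_\psi f(\phi)$, and define $\bar g$ in the same way. Then
\[
\Cov(f,g)=\E\Cov_\psi(f,g)+\Cov(\bar f,\bar g).
\]
We estimate the two terms in turn.

\medskip\noindent{\bf Estimate 1.}
Given $\psi$, the $\tau_i$ are independent. Expand $f$ and $g$ in martingale differences, and apply \eqref{BL} in each variable. This gives
\[
|\E\Cov_\psi(f,g)|\le s^2\sum_{i\in I}\|\partial_{v_i}f\|_{L_2}\|\partial_{v_i}g\|_{L_2}
\le s^2\sum_{i\in I}\sum_{x,y\in Q_i^*}\|\partial_xf\|_{L_2}\|\partial_yg\|_{L_2}.
\]
This is bounded by the right side of \eqref{decay}, and for $f=g$ by the right side of \eqref{gap}.

\medskip\noindent{\bf Estimate 2.}
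For a vector field $G$, put $\widehat G=G-\sum_{i\in I}\gamma_i^G(\tau_i)v_i$. We differentiate
\[
\bar f(\psi)=\int f\Bigl(\psi-\sum_it_iv_i\Bigr)\prod_i\varrho_i(t_i)\,\dif t
\]
and integrate by parts, using Lemma~\ref{hessian}. The result is
\[
\langle D\bar f,G\rangle=\E_\psi\langle Df(\phi),\widehat G\rangle .
\]
In particular $\bar f$ is Lipschitz. By Lemma~\ref{hessian} and Proposition~\ref{averaged},
\begin{equation}\label{hat}
\E\,\widehat G_y^2\le Cs^2\cQ(G)\ \text{ for each }y,\qquad\E\|\widehat G\|^2\le C\ell^ds^2\cQ(G)=C\ell^4\cQ(G).
\end{equation}

Let $G$ be the field associated with $\bar f$ in \eqref{HS}. Then
\[
\Var\bar f=\cQ(G)=\E\langle Df,\widehat G\rangle\le\bigl(C\ell^4\,\E|Df|^2\,\cQ(G)\bigr)^{1/2},
\]
which completes the proof of \eqref{gap}.

Next write $G=\sum_xG^x$, where $G^x$ solves $\cQ(G^x,G')=\E[\partial_xf\;\widehat{G'}_x]$ for all $G'$. It exists by \eqref{hat} and the Riesz representation theorem. Fix $x$, and take $S$ from Lemma~\ref{weight}. Since $S$ is constant on each $B(z_i,4L)$, multiplication by $S$ commutes with $G\mapsto\widehat G$. With $F=SG^x$, we have
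\[
\tfrac12\cQ(F)\le\cQ(G^x,SF)=S_x\,\E[\partial_xf\;\widehat F_x]\le Cs\,\|\partial_xf\|_{L_2}\cQ(F)^{1/2}.
\]
By \eqref{hat} again,
\[
\|(\widehat{G^x})_y\|_{L_2}=S_y^{-1}\|\widehat F_y\|_{L_2}\le Cs^2e^{-c|x-y|/\ell}\|\partial_xf\|_{L_2}.
\]
By \eqref{HS}, $\Cov(\bar f,\bar g)=\sum_{x,y}\E[\partial_yg\,(\widehat{G^x})_y]$, and \eqref{decay} follows.

\medskip
It remains to prove \eqref{sharp}. For $|x-y|\le\ell$, Proposition~\ref{averaged} gives $\E(G_x-G_y)^2\le Cs^2\ell^{-1}|x-y|\,\cQ(G)$ for every $G$. The added noise is independent of $\phi$, so \eqref{HS} implies
\[
\Var(\phi_x-\phi_y)\le\Var(\psi_x-\psi_y)\le Cs^2|x-y|/\ell .
\]
By Proposition~\ref{lower}, this is at most $\frac14\Var\phi_x$ when $|x-y|\le c\ell$. Then $\Cov(\phi_x,\phi_y)\ge\frac12\Var\phi_x\ge cs^2$.
\end{proof}

\begin{corollary}\label{limit}
As $\Lambda\uparrow\Z^d$, the measures $\mu_\Lambda$ converge weakly, and in all moments, to a translation invariant measure $\mu_\infty$. It satisfies \eqref{twopoint} and \eqref{tail}, and also \eqref{sharp} if $\ell>1$.
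\end{corollary}

\begin{proof}
Let $f$ be a smooth, compactly supported function of finitely many heights, all in $\Lambda$. Let $\Lambda'=\Lambda\cup\{y\}$, where $y\notin\Lambda$. Put
\[
\kappa=(\Delta^2)_{yy},\qquad a(\phi)=\sum_{x\ne y}(\Delta^2)_{xy}\phi_x,\qquad Z(a)=\int e^{-\kappa t^2/2-at-U(t)}\dif t .
\]
The marginal of $\mu_{\Lambda'}$ on $\R^\Lambda$ is proportional to $Z(a(\phi))\mu_\Lambda$. With $g=1/Z(a(\phi))$, we therefore have
\[
\E_\Lambda f-\E_{\Lambda'}f=\Cov_{\Lambda'}(f,g)/\E_{\Lambda'}g .
\]
Since $U$ is bounded near $0$, $Z(a)\ge c_Ue^{c_U|a|}$. Also $0\le(\log Z)''\le1/\kappa$, by \eqref{BL} and approximation. So $1/Z$ has a bounded derivative. By \eqref{tail}, $\E_{\Lambda'}g\ge c_U$. As $g$ depends only on heights within distance $2$ of $y$, \eqref{decay} gives
\[
|\E_\Lambda f-\E_{\Lambda'}f|\le C_{U,f}\,e^{-c|y|/\ell}.
\]
This is summable in $y$. Hence $\E_\Lambda f$ converges, and the limit does not depend on the exhausting sequence, which gives translation invariance. Tightness and uniform integrability follow from \eqref{tail}.
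\end{proof}

\begin{remark}
{\rm By \eqref{sharp}, neither $\ell^{2\zeta}$ nor $\ell$ can be replaced in \eqref{twopoint} by a quantity of smaller order. Taking for $f$ the sum of the heights in a cube of side $c\ell$ shows that the order $\ell^4$ in \eqref{gap} is optimal too. It is in this sense that $\ell$ is the correlation length. We do not prove a lower bound for $|\Cov(\phi_x,\phi_y)|$ when $|x-y|\gg\ell$, where the covariance is expected to change sign.}
\end{remark}

\section{Example: Hard Walls}\label{S:ex}
We finish with the two models of the introduction. Below, $\asymp$ denotes equality up to factors depending only on $d$.

\paragraph{Two walls}
Let $U=0$ on $[-D/2,D/2]$ and $U=\infty$ elsewhere, with $D>1$. Then $\mu_\Lambda$ is the membrane model with zero boundary values, conditioned to stay between the walls. Here $s=D$ and $\ell=D^{1/\zeta}$.

\paragraph{One wall and a pressure}
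Let $X_x$ be the height above the wall, with potential $PX_x$ for $X_x\ge0$ and $\infty$ for $X_x<0$, where $0<P<1$. The sublevel set in \eqref{balance} is $[0,\ell^{-d}/P]$. Hence
\[
\ell=P^{-2/(4+d)},\qquad s=P^{-(4-d)/(4+d)},\qquad X_x=\phi_x+s/2 .
\]
Under $\mu_\infty$, \eqref{tail} gives $\E X_x\le Cs$ and $\E X_x^3\le Cs^3$, while \eqref{sharp} gives $\E X_x^2\ge cs^2$. Since $X_x\ge0$, we have $(\E X_x^2)^2\le\E X_x\,\E X_x^3$, and so $\E X_x\asymp s$.

\medskip
For $d=2$ these are the scaling laws of Helfrich and of Lipowsky and Leibler.

\begin{corollary}
Let $d=2$, and consider the infinite volume measure $\mu_\infty$. Between two walls a distance $D>1$ apart,
\[
\Var\phi_x\asymp D^2,\qquad|\Cov(\phi_x,\phi_y)|\le CD^2e^{-c|x-y|/D}.
\]
Above one wall, under a pressure $0<P<1$,
\[
\E X_x\asymp P^{-1/3},\quad\Var X_x\asymp P^{-2/3},\quad|\Cov(X_x,X_y)|\le CP^{-2/3}e^{-cP^{1/3}|x-y|}.
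\]
The covariance is comparable to the variance for $|x-y|\le cD$ and for $|x-y|\le cP^{-1/3}$, respectively.
\end{corollary}

For $d=3$, the two correlation lengths are $D^2$ and $P^{-2/7}$, and the mean height above a single wall has order $P^{-1/7}$. For $d=1$ and two walls, $\ell=D^{2/3}$ is Odijk's deflection length for a stiff polymer in a channel \cite{Odi}.

\end{document}
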